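\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\def\qed{\hfill\rule{2mm}{2mm}\medskip}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ex}[1]{\mathrm{e}^{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\x}{\mathsf{x}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ga}{\gamma}
\newcommand{\be}{\beta}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\boldsymbol}
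\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Ultraviolet asymptotics of the two-point functions of field exponentials in the 1+1 dimensional Sine-Gordon model\par}

\vspace{1cm}
{\bf Abstract}\\[4mm]
\parbox{13cm}{\small We determine the short-distance behaviour of the form factor series for the two-point function of the Sine-Gordon exponentials $\ex{\ii g\ga\varphi/2}$, $|\Re\ga|<1$. All soliton and breather contributions are summed, at any coupling $0<g^2<8\pi$ off the reflectionless points. The series behaves as the free boson correlator $C\,r^{g^2\ga_1\ga_2/8\pi}$, and for real $\ga_1,\ga_2$ it has a complete asymptotic expansion in the powers predicted by conformal perturbation theory. It follows that the spectral measure of the field $\varphi$ has total mass one, as the canonical commutation relations require. The proof rewrites the series as a one-dimensional Coulomb gas and computes the whole spectrum of its transfer operator.}
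\end{center}

\tableofcontents

\section{Introduction}

The bootstrap approach builds an integrable quantum field theory from its particle content and its $S$-matrix. One solves the form factor equations \cite{KW,SmBook} and then defines the correlation functions as sums over intermediate states. The Lagrangian plays no role in this construction, so one has to show afterwards that the outcome is the intended model. The Sine-Gordon model, $\frac12\partial_\mu\varphi\,\partial^\mu\varphi+\mu\cos(g\varphi)$, is a relevant perturbation of the massless boson. The basic test is therefore the short-distance law
\begin{equation}\label{UV}
\big\langle \ex{\ii\frac{g\ga_1}{2}\varphi(\bs x)}\,\ex{\ii\frac{g\ga_2}{2}\varphi(\bs 0)}\big\rangle\;\sim\;C\,|\bs x|^{\frac{g^2}{8\pi}\ga_1\ga_2}\,,\qquad \bs x\to\bs 0\,.
\end{equation}
A form factor series is a large-distance expansion, and every particle number contributes to \eqref{UV}.

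Form factors for these exponentials were proposed by Smirnov \cite{SmBook} for special $\ga$ and by Lukyanov \cite{Lu} in general. Recently Kozlowski and Simon \cite{KS}, extending \cite{BFKZ,BK2}, wrote them in all sectors as off-shell Bethe Ansatz integrals and proved the bootstrap equations. They state the identification with $\ex{\ii g\ga\varphi/2}$ as a conjecture, and leave the analysis of the two-point function open.

Laws such as \eqref{UV} have been derived from form factors in models equivalent to free fermions, where the series is a Fredholm determinant. This covers the Ising model \cite{MTW} and the point $g^2=4\pi$ \cite{BT,BL,BMW}. For interacting models, it has long been known that the series can be viewed as the partition function of a gas on an interval of length $2\ln(1/|\bs x|)$, the exponent being its pressure \cite{CM,Sm90}. Babujian and Karowski \cite{BK3} computed the first two terms of the resulting cluster expansion for the Sinh-Gordon model. For that model Kozlowski \cite{Koz} proved convergence of the series, with bounds that are not uniform as $\bs x\to\bs0$. Sum rules that probe the ultraviolet limit of the Sine-Gordon model have been tested numerically, see \textit{e.g.} \cite{LSS}.

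In this work we prove \eqref{UV} for the interacting Sine-Gordon model, in both the repulsive and the attractive regime. We show that the corrections, to all orders, only involve the powers predicted by conformal perturbation theory \cite{Zam}. We also prove the sum rule which expresses the canonical commutation relations.

The proof has three steps. First, the sum over soliton indices in a product of two form factors is a single domain wall partition function. Izergin's formula \cite{Iz} turns the series into a scalar gas with four species, and a shift of contours absorbs all the breathers. Second, this gas is superstable in the sense of \cite{Ru}. It thus has a Hilbert--Schmidt transfer operator of Ruelle--Mayer type \cite{May}, whose traces are the partition functions of the gas on a circle. Third, we compute these partition functions exactly. On a circle, the gas is a Gaussian perturbation of a matrix model of type $\widehat A_3$, which has a free fermion representation as in \cite{Kos}. For the normalisation imposed by the kinematic pole axiom, that matrix model turns out to be exactly Gaussian. The idea of making the rapidity periodic is suggested by the vertex operator approach to lattice models \cite{JM,LP}, but no result on these models is used.

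The paper is organised as follows. Section \ref{S2} recalls the form factors and defines the series. Section \ref{S3} states the results. The three steps above occupy Sections \ref{S4}, \ref{S5} and \ref{S6}, and Section \ref{S7} combines them. Appendix \ref{AppA} proves the stability estimate and Appendix \ref{AppB} the hermiticity of the form factors.

\section{The form factor series of the Sine-Gordon model}\label{S2}

\subsection{The $S$-matrix and the auxiliary functions}

We follow the conventions of \cite{KS}, where the facts recalled in this subsection can be found. Set
\begin{equation}
\xi=\frac{\pi g^2}{8\pi-g^2}\,,\qquad \nu=\frac\pi\xi\,,\qquad \om=1+\nu\,,\qquad \Delta=\frac1\om=\frac{g^2}{8\pi}\,,\qquad \mathbb S=\xi\N+2\pi\N\,,
\end{equation}
where $0\in\N$. As in \cite{KS}, we assume that $\nu\notin\N$. The particles are the soliton $+$ and the antisoliton $-$, whose mass we set to $1$, and the breathers $\mathfrak b_k$, $1\le k<\nu$, of mass $2\sin(k\xi/2)$. We write $\mathfrak X$ for this set of labels, $m_\tau$ for the mass of $\tau\in\mathfrak X$, and $\be_{ij}=\be_i-\be_j$. The letters $c,C$ denote positive constants which may change from line to line.

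For $0<\Im\theta<2\pi$, the minimal form factor is
\begin{equation}\label{defF}
\F(\theta)=\exp\int_0^\infty\frac{\dd t}{t}\,\kappa(t)\,\frac{1-\cos t(\theta-\ii\pi)}{\sinh\pi t}\,,\qquad \kappa(t)=\frac12\Big(1+\tanh\frac{\pi t}2\coth\frac{\xi t}2\Big)\,.
\end{equation}
It extends meromorphically and satisfies $\F(2\ii\pi-\theta)=\F(\theta)$. In $-\pi<\Im\theta<2\pi$ it is holomorphic, and its zeroes are simple and located on $-\ii\xi\N$. It has a simple pole at $-\ii\pi$. The poles of
\[
\phi(\theta)=\frac1{\F(\theta)\F(\theta+\ii\pi)}
\]
lie on $-\ii\mathbb S$ and $\ii\pi+\ii\mathbb S$, and those with $|\Im\theta|<2\pi$ are simple. The function $1/\big(\phi(\theta)\phi(-\theta)\big)$ is a constant multiple of $\sinh\theta\,\sinh\nu\theta$.

Write $\sh\theta=\sinh\nu\theta$ and $\chi=\ii(\xi-\pi)$. The soliton $S$-matrix is $S(\theta)=\wt S(\theta)\,\F(\theta)/\F(-\theta)$, where $\wt S$ is the six-vertex matrix with weights $1$, $\wt b(\theta)=\sh\theta/\sh(\theta+\chi)$ and $\wt c(\theta)=\sh\chi/\sh(\theta+\chi)$. One has
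\begin{equation}\label{phib}
\phi(-\theta)\,\wt b(\theta)=\phi(\theta-\ii\pi)\,,\qquad \wt c(\theta)=\ex{\nu\theta}\big(1+\ex{-\ii\pi\nu}\,\wt b(\theta)\big)\,.
\end{equation}
Let $P$ be the permutation operator and $\mathfrak u_k=\pi-k\xi$. There are non-zero, purely imaginary constants $r_k$ such that
\begin{equation}\label{resS}
\Res_{\theta=\ii\mathfrak u_k}PS(\theta)=-\ii r_k^2\,\bs\varphi_k\bs\varphi_k^{\mathtt t}\,,\qquad \bs\varphi_k=\tfrac1{\sqrt2}\big(\mathtt v^+\otimes \mathtt v^-+(-1)^k\mathtt v^-\otimes \mathtt v^+\big)\,.
\end{equation}

\subsection{The form factors}

Let $n=2m$ and $|\Re\ga|<1$. Let $\wt C(u)$ be the lower left entry of $\wt S_{10}(\be_1-u)\cdots\wt S_{n0}(\be_n-u)$, and let $\Omega$ be the covector with all spins $+$. The soliton form factors of $\ex{\ii g\ga\varphi/2}$ proposed in \cite[Conjecture 4.1]{KS} are the covectors
\begin{equation}\label{FF}
\Psi^{(\ga)}(\bs\be)=\frac1{m!}\Big(\frac{-\F'(0)^2}{2\pi}\Big)^{m}\int_{\mathscr C^m}\!\dd^mu\;\Omega\,\wt C(u_1)\cdots\wt C(u_m)\;
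\ex{\frac\ga2\sum\be_j-\ga\sum(u_k+\frac{\ii\pi}2)}\,
\frac{\prod_{i<j}\F(\be_{ij})\prod_{j,k}\phi(u_k-\be_j)}{\prod_{k\ne l}\phi(u_k-u_l)}\,.
\end{equation}
Here we have taken the twist out of the monodromy matrix and expressed the constant $\varkappa$ of \cite{KS} through $\F'(0)$, as in \cite[Appendix B.4.2]{KS}. The contour $\mathscr C$ passes above the points $\be_j-\ii\mathbb S$ and $\be_j-\ii\pi-\ii\xi\N^*$, and below the points $\be_j+\ii\pi+\ii\mathbb S$ and $\be_j-\ii\pi+\ii\xi\N$. The vacuum expectation value is normalised to $1$.

By \cite[Theorem 3.1]{KS}, $\Psi=\Psi^{(\ga)}$ is translation invariant and satisfies
\begin{align}
\Psi(\dots,\be_i,\be_{i+1},\dots)&=\Psi(\dots,\be_{i+1},\be_i,\dots)\,P_{i\,i+1}S_{i\,i+1}(\be_{i\,i+1})\,,\label{ax1}\\
\Psi(\be_1+2\ii\pi,\be_2,\dots,\be_n)&=\Psi(\bs\be)\,S_{21}(\be_{21})\cdots S_{n1}(\be_{n1})\,\ex{\ii\pi\ga\sigma^z_1}\,,\label{ax2}\\
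-\ii\Res_{\be_{1n}=\ii\pi}\Psi(\bs\be)&=\mathtt c_{1n}\otimes\Psi(\be_2,\dots,\be_{n-1})\big\{S_{2n}(\be_{2n})\cdots S_{n-1\,n}(\be_{n-1\,n})-\ex{\ii\pi\ga\sigma_1^z}\big\}\,,\label{ax3}
\end{align}
where the pole is simple and $\mathtt c=(\mathtt v^+\otimes\mathtt v^-+\mathtt v^-\otimes\mathtt v^+)^{\mathtt t}$. Moreover $\Psi^{(0)}=0$ for $n\geq2$, see \cite{BK2} or \cite[Appendix E.2]{KS}.

A breather $\mathfrak b_k$ of rapidity $\lambda$ is obtained from two adjacent variables $\be_1,\be_2$ with $\be_1+\be_2=2\lambda$. One takes the residue at $\be_{12}=\ii\mathfrak u_k$ and contracts with $\bs\varphi_k/r_k$ \cite[Section 2.4]{KS}. This defines all the form factors $\mathscr F^{(\ga)}_{\bs\tau}(\bs\lambda)$, $\bs\tau\in\mathfrak X^N$. They satisfy \eqref{ax1} with the full $S$-matrix.

\begin{lemma}\label{poles}
The singularities of $\Psi^{(\ga)}(\bs\be)/\prod_{i<j}\F(\be_{ij})$ lie on the hyperplanes $\be_{ij}\in\ii\pi\pm\ii\mathbb S$, $i<j$. Away from them, this function is analytic in $\ga$ and in $\xi\in(0,\infty)$.
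\end{lemma}

\Proof The coordinates of $\Omega\,\wt C(u_1)\cdots\wt C(u_m)$ are symmetrisations in $\bs u$ of expressions
\[
\prod_{k<l}\wt b(u_k-u_l)^{-1}\prod_k\wt c(\be_{j_k}-u_k)\prod_{j<j_k}\wt b(\be_j-u_k)\,,
\]
see \cite{KBI}. The poles at $u_k-u_l\in\ii\xi\Z$ are cancelled in \eqref{FF}. By \eqref{phib}, the integrand is then a finite sum of integrable terms of the following form: an entire function of $\bs u$, times one factor $\prod_{j\le J_k}\phi(\be_j-u_k-\ii\pi)\prod_{j>J_k}\phi(u_k-\be_j)$ for each $k$. The poles of such a factor pinch the contour only on the stated hyperplanes. \qed

Set $\bs\lambda^*=(\lambda_N,\dots,\lambda_1)$ and $\bs\tau^*=(\bar\tau_N,\dots,\bar\tau_1)$, where $\bar\pm=\mp$ and $\bar{\mathfrak b}_k=\mathfrak b_k$. The next lemma is proved in Appendix \ref{AppB}.

\begin{lemma}\label{herm}
For real $\bs\lambda$, one has $\overline{\mathscr F^{(\ga)}_{\bs\tau}(\bs\lambda)}=\mathscr F^{(-\bar\ga)}_{\bs\tau^*}(\bs\lambda^*)$.
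\end{lemma}

\subsection{The two-point function}

The bootstrap program assigns to the left-hand side of \eqref{UV}, at space-like distance $r>0$, the series
\begin{equation}\label{series}
\G_{\ga_1,\ga_2}(r)=\sum_{N\ge0}\ \sum_{\bs\tau\in\mathfrak X^N}\int_{\R^N}\frac{\dd^N\lambda}{N!\,(2\pi)^N}\,\mathscr F^{(\ga_1)}_{\bs\tau}(\bs\lambda)\,\mathscr F^{(\ga_2)}_{\bs\tau^*}(\bs\lambda^*)\,\ex{-r\sum m_{\tau_j}\cosh\lambda_j}\,.
\end{equation}
After summation over $\bs\tau$, the integrand is symmetric in $\bs\lambda$. We write $\Gamma=\ga_1+\ga_2$, and often abbreviate $\G_{\ga_1,\ga_2}$ to $\G$.

\section{Main results: the short-distance expansion}\label{S3}

\begin{theorem}\label{main}
Let $0<g^2<8\pi$ with $\nu\notin\N$, and let $|\Re\ga_1|,|\Re\ga_2|<1$. The series \eqref{series} converges absolutely for every $r>0$, and behaves as follows when $r\to0^+$.
\begin{itemize}
\item[i)] If $|\Re\Gamma|<1/\Delta$, then for any $\delta<\min\big(4-4\Delta,\,2-2\Delta|\Re\Gamma|\big)$,
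\begin{equation}\label{lead}
\G_{\ga_1,\ga_2}(r)=r^{\Delta\ga_1\ga_2}\big(C(\ga_1,\ga_2)+\mathrm O(r^\delta)\big)\,,
\end{equation}
locally uniformly in $(\ga_1,\ga_2)$. The function $C$ is holomorphic, $C(\ga,0)=1$, and $C(\ga,-\ga)>0$ for every $\ga\in(-1,1)$.
\item[ii)] If $\ga_1,\ga_2$ are real, there are polynomials $P_{n,j,k}$ such that, as an asymptotic expansion,
\begin{equation}\label{full}
\G_{\ga_1,\ga_2}(r)\ \simeq\ r^{\Delta\ga_1\ga_2}\sum_{n\in\Z}\ \sum_{j,k\ge0}P_{n,j,k}(\ln r)\;r^{\,2\Delta n(n+\Gamma)+(2-2\Delta)(|n|+2j)+2k}\,.
\end{equation}
\end{itemize}
\end{theorem}

The powers in \eqref{full} are those of conformal perturbation theory. The term $(n,j,k)$ corresponds to a spinless descendant of level $k$ of $\ex{\ii g(\Gamma+2n)\varphi/2}$, which enters the operator product expansion at order $|n|+2j$ in the perturbation $\cos(g\varphi)$.

The form factors of the field itself are $\mathscr F^{\varphi}=\frac{2}{\ii g}\,\partial_\ga\mathscr F^{(\ga)}|_{\ga=0}$. Let $\G_\varphi$ be the series \eqref{series} built from two copies of them.

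\begin{theorem}\label{sumrule}
Under the same assumption on $g$, one has $\G_\varphi(r)=-\frac1{2\pi}\ln r+\mathrm{const}+\mathrm O(r^\delta)$ for any $\delta<\min(4-4\Delta,2)$, and
\begin{equation}\label{SR}
\sum_{N\ge1}\ \sum_{\bs\tau\in\mathfrak X^N}\int_{\R^{N-1}}\frac{\dd^{N-1}\lambda}{N!\,(2\pi)^{N-1}}\,\big|\mathscr F^\varphi_{\bs\tau}(\lambda_1,\dots,\lambda_{N-1},0)\big|^2=\frac12\,.
\end{equation}
Equivalently, $\G_\varphi(r)=\frac1{2\pi}\int K_0(\mu r)\,\dd\rho(\mu)$ for a probability measure $\rho$.
\end{theorem}

The condition $\int\dd\rho=1$ is the vacuum expectation value of the relation $[\varphi(x),\partial_t\varphi(y)]=\ii\delta(x-y)$.

\section{A Coulomb gas representation}\label{S4}

\subsection{The gas}

We consider finite configurations of particles at positions $z_j\in\mathbb C$, with $x_j=\Re z_j$. Each particle has a species $\al_j\in\{A,B,1,2\}$ and a charge $q_j=q_{\al_j}$, where
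\[
q_A=q_B=(1,1)\,,\qquad q_1=(-2,0)\,,\qquad q_2=(0,-2)\,.
\]
The height function $h(x)=\sum_{x_j<x}q_j$ takes values in $\mathbb L=\{h\in\Z^2:h_1\equiv h_2\bmod2\}$. A configuration is neutral if $\sum q_j=0$. Its particle numbers are then
\[
N_1=N_2=m\,,\qquad N_A=m+d\,,\qquad N_B=m-d\,,\qquad N=4m\,.
\]

Let $G$ be a function with a simple zero at $0$, and $\phi_G(z)=1/\big(G(z)G(z+\ii\pi)\big)$. Define pair interactions by $K_{\be\al}(z)=K_{\al\be}(-z)$, $K_{12}=1$ and, for $\iota\in\{1,2\}$,
\begin{equation}\label{K}
K_{AA}=K_{BB}=G(z)G(-z),\quad K_{AB}=\frac{G(z+\ii\pi)^2G(z)}{G(-z)},\quad K_{A\iota}=K_{\iota B}=\phi_G(z),\quad K_{\iota\iota}=\frac1{\phi_G(z)\phi_G(-z)}.
\end{equation}
They satisfy $\prod_\be K_{\al\be}(z)=1$ for each $\al$. Set
\begin{equation}\label{W}
W[G]=\Big(\frac{\ii G'(0)}{2\pi}\Big)^N G(\ii\pi)^{N_1+N_2}\prod_{i<j}K_{\al_i\al_j}(z_i-z_j)\,.
\end{equation}
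The prefactor is such that replacing $G$ by $G\ex{\psi}$ multiplies $W[G]$ by $\exp\big\{\frac12\sum_{i,j}\ln K_{\al_i\al_j}(z_i-z_j)\big\}$, where $K$ is built from $\ex\psi$ and the terms $i=j$ are included. Unless stated otherwise, $K$ is built from $G=\F$.

Let $y_j=z_j-\ii\pi/2$ for species $A$, $y_j=z_j+\ii\pi/2$ for species $B$, and $y_j=z_j$ otherwise. Fix a sign $s=\pm1$ and put
\begin{equation}\label{calW}
Y=\sum_jq_jy_j\,,\quad \wt\ga=(\ga_1+s\nu,\ga_2+s\nu)\,,\quad \vartheta=\pi(\Gamma+s\nu)\,,\quad
\mathcal W=W[\F]\,\ex{\frac12\wt\ga\cdot Y+\ii\vartheta d}\,.
\end{equation}
The dot always denotes the bilinear scalar product. For $0<4\eta<\min(\pi,\xi)$, we integrate over the cycles
\begin{equation}\label{cycles}
A:\ \R-\ii\eta\,,\qquad B:\ \R+\ii\eta\,,\qquad 1,2:\ [\R-2\ii\eta]-[\R]+[\R+2\ii\eta]\,,
\end{equation}
with the measure $\mathcal Dz=\dd^Nz/(N_A!\,N_B!\,N_1!\,N_2!)$.

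\begin{prop}\label{gas}
Let $\G^{(m)}$ be the sum of the terms of \eqref{series} with $n$ solitons or antisolitons and $p$ breathers such that $n+2p=2m$. For either sign $s$,
\begin{equation}\label{Gm}
\G^{(m)}(r)=\sum_{|d|\le m}\int\mathcal Dz\;\mathcal W\prod_{\al_j=A}\ex{-\ii r\sinh z_j}\prod_{\al_j=B}\ex{\ii r\sinh z_j}\,.
\end{equation}
\end{prop}

The proof occupies the next two subsections.

\subsection{Summation over the soliton indices}

Let $n=2m$ and $\mathcal R(\bs\be)=\sum_{\bs\tau\in\{\pm\}^n}\Psi^{(\ga_1)}_{\bs\tau}(\bs\be)\Psi^{(\ga_2)}_{\bs\tau^*}(\bs\be^*)$. Call $u_1,\dots,u_m$ and $u_{m+1},\dots,u_n$ the integration variables of the two factors. The matrix $\wt S$ is symmetric and invariant under spin reversal. Hence reversing the order of the sites turns $\wt C$ into the transpose of the upper right entry $\wt B$, and reversing all spins turns $\wt B$ back into $\wt C$. The sum over $\bs\tau$ of the product of the two Bethe covectors is therefore $\Omega\,\wt C(u_1)\cdots\wt C(u_n)(\mathtt v^-)^{\otimes n}$. This is the domain wall partition function. By \cite{Iz,KBI}, it equals
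\[
\frac{\prod_{j,k}\sh(\be_j-u_k)}{\prod_{j<k}\sh(\be_j-\be_k)\sh(u_k-u_j)}\;\det\Big[\frac{\sh\chi}{\sh(\be_j-u_k)\sh(\be_j-u_k+\chi)}\Big]\,.
\]
Split each row by means of
\[
\frac{\sh\chi}{\sh\theta\,\sh(\theta+\chi)}=\ex{s\nu\theta}\Big(\frac1{\sh\theta}+\frac{\ex{-\ii\pi s\nu}}{\sh(\theta+\chi)}\Big)\,,
\]
and evaluate the resulting Cauchy determinants. The partition function becomes
\[
\ex{s\nu\sum(\be_j-u_j)}\sum_{I\subset\{1,\dots,n\}}\ex{-\ii\pi s\nu|I|}\;\frac{\prod_{j\in I}\prod_k\wt b(\be_j-u_k)}{\prod_{j\in I}\prod_{k\notin I}\wt b(\be_{jk})}\,.
\]
Now place a particle $A$ at $a_j=\be_j-\ii\pi/2$ for $j\in I$, and a particle $B$ at $b_j=\be_j+\ii\pi/2$ for $j\notin I$. Place a particle at $v_k=u_k+\ii\pi/2$, of species $1$ if $k\le m$ and of species $2$ otherwise. By \eqref{phib},
\[
\phi(u_k-\be_j)\,\wt b(\be_j-u_k)=\phi(a_j-v_k)\qquad\text{and}\qquad \F(\theta)\F(-\theta)/\,\wt b(\theta)=K_{AB}(\theta-\ii\pi)\,.
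\]
The exponential factors combine into $\exp\{\frac12\wt\ga\cdot\sum q_jz_j+\frac{\ii\pi}2\Gamma d\}=\exp\{\frac12\wt\ga\cdot Y+\ii\vartheta d\}$. Thus
\begin{equation}\label{RI}
\frac{\mathcal R(\bs\be)}{(2\pi)^n}=\sum_I\mathcal I(\bs\be_I\,|\,\bs\be_{I^c})\,,\qquad \mathcal I=\frac1{m!^2}\int\dd^nv\;\mathcal W\,.
\end{equation}
The $v$-contour passes below $a_j+\ii\mathbb S$ and $b_j+\ii\pi+\ii\mathbb S$, and above $a_j-\ii\pi-\ii\mathbb S$ and $b_j-\ii\mathbb S$. Each integral converges because $|\Re\wt\ga_\iota|<\om$, and grows at most exponentially in $\bs\be$ away from its poles. Both facts can be read off from \eqref{local} below.

\subsection{Absorption of the breathers}

Write $\bs\be'=\bs\be_I$ and $\bs\be''=\bs\be_{I^c}$. For $\Im a_j=-\eta$ and $\Im b_j=\eta$, the $v$-contour is equivalent to the cycle in \eqref{cycles}. So the right-hand side of \eqref{Gm} equals
\begin{equation}\label{shifted}
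\sum_{N_A+N_B=2m}\frac1{N_A!N_B!}\int_{\Im\be'=y}\int_{\Im\be''=-y}\mathcal I(\bs\be'|\bs\be'')\,\ex{-r\sum\cosh\be_j}\qquad\text{with}\quad y=\frac\pi2-\eta\,.
\end{equation}
We lower $y$ to $0$. In the region $0\le\Im\be'_i,-\Im\be''_j<\pi/2$, the $v$-contour is pinched only at $a_i-b_j=-\ii k\xi$, that is at $\be'_i-\be_j''=\ii\mathfrak u_k$. Since $K_{\iota\iota}$ vanishes on $\ii\xi\Z$, at most one variable of each species can be evaluated at the poles $a_i+\ii\xi\N$. Hence the integrals over species $1$ and $2$ each have at most a simple pole there. As $K_{AB}(-\ii k\xi)=0$, the pole of $\mathcal I$ is at most simple. Moreover, because of $K_{AA}$ and $K_{BB}$, the function $\mathcal I$ vanishes when two variables $\be'$, or two variables $\be''$, differ by an element of $\ii\xi\Z$.

When $y$ passes $\mathfrak u_k/2$, move the $\be'$-contours one at a time. This produces residues at $\be'_i=\lambda+\ii\mathfrak u_k/2$, $\be''_j=\lambda-\ii\mathfrak u_k/2$, where $\lambda$ may be taken real. Consider a third variable $\be'_l$. Its poles at $\be''_j+\ii\mathfrak u_{k'}=\be'_i-\ii(k'-k)\xi$ are cancelled by the zeroes above when $k'\ge k$. When $k'<k$, they lie above all later positions of $\be'_l$. The same holds for a third variable $\be''_l$. Therefore only disjoint pairs are formed, and \eqref{shifted} equals
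\begin{equation}\label{pairs}
\sum_{n+2p=2m}\frac{(-2\ii\pi)^p}{n!\,p!}\sum_{k_1,\dots,k_p}\int_{\R^{n+p}}\ \sum_I\ \Res\,\mathcal I(\bs\be_I|\bs\be_{I^c})\,\ex{-r\sum\cosh\be_j}\,.
\end{equation}
Here the residue is taken at $\be_{2i-1}-\be_{2i}=\ii\mathfrak u_{k_i}$ for $i\le p$, and $I$ runs over the sets containing $1,3,\dots,2p-1$ but none of $2,4,\dots,2p$. A pair contributes $\exp\{-2r\sin(k\xi/2)\cosh\lambda\}$ to the exponential, as a breather should.

Assume first that $2\nu\notin\N$. Then the other sets $I$ in \eqref{RI} do not contribute to the residue, so the sum over $I$ in \eqref{pairs} gives $(2\pi)^{-2m}\Res\mathcal R$. By Lemma \ref{poles}, $\Psi(\dots,\be_2,\be_1,\dots)$ is regular at $\be_{12}=\ii\mathfrak u_k$. Let $\mathscr F$ be the form factor in which this pair is replaced by $\mathfrak b_k$. Equations \eqref{resS} and \eqref{ax1} give
\[
\Res\Psi(\dots,\be_1,\be_2,\dots)=r_k\,\mathscr F\otimes\bs\varphi_k^{\mathtt t}\,,\qquad \Psi(\dots,\be_2,\be_1,\dots)\,\bs\varphi_k=\frac{\ii}{r_k}\mathscr F\,.
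\]
The map $\bs\tau\mapsto\bs\tau^*$ fixes $(+,-)$ and $(-,+)$. Hence $\Res\mathcal R=\ii^p\sum\mathscr F_{\bs\tau}^{(\ga_1)}(\bs\lambda)\mathscr F_{\bs\tau^*}^{(\ga_2)}(\bs\lambda^*)$, the sum being over the remaining soliton indices, and \eqref{pairs} is $\G^{(m)}$. The resulting identity between integrands extends to odd integers $2\nu$ by continuity in $\xi$. This proves Proposition \ref{gas}. \qed

\subsection{Stability}

The Fourier coefficients of the interactions \eqref{K} are encoded in the following matrix, indexed by $(A,B,1,2)$, where $\x=\ex{-\pi t}$:
\begin{equation}\label{E}
\E(t)=\frac{\kappa(t)}{1-\x^2}
\begin{pmatrix}
1+\x^2&1+2\x-\x^2&-1-\x&-1-\x\\
\x^2+2\x-1&1+\x^2&-\x-\x^2&-\x-\x^2\\
-\x-\x^2&-1-\x&(1+\x)^2&0\\
-\x-\x^2&-1-\x&0&(1+\x)^2
\end{pmatrix},\qquad \kappa(t)=\frac{1-\x^{\om/\nu}}{(1+\x)(1-\x^{1/\nu})}\,.
\end{equation}
Its rows and columns sum to zero. We set $\E_0=\E(+\infty)$ and $\M(t)=\E(t)-\E_0$.

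For a configuration $X$, let $|X|^2$ be the number of pairs $(i,j)$ with $|x_i-x_j|\le1$, the pairs $i=j$ included. The following estimate is proved in Appendix \ref{AppA}.

\begin{prop}\label{stab}
Let $0<\eps<1$. If $\eta$ is small enough, there are $c,C>0$ such that every neutral configuration $X$ on the lines \eqref{cycles} satisfies
\[
\big|W[\F]\big|\le\exp\Big\{-(1-\eps)\frac\om4\int_\R|h(x)|^2\dd x-c|X|^2+CN\Big\}\,.
\]
\end{prop}

\section{The transfer operator}\label{S5}

\subsection{Local form of the weights}

Put $z=\theta-\ii\pi$. From \eqref{defF}, there is a constant $c_\infty$ such that
\begin{equation}\label{f}
\F(\theta)=\ex{\frac\om4z\,\mathrm{sgn}(\Re z)+c_\infty}\,\mathsf f(\theta)\,,\qquad \ln\mathsf f(\theta)=-\frac12\int_{\R+\ii0}\frac{\kappa(t)\,\ex{\ii tz}}{t\sinh\pi t}\,\dd t\quad\text{for }\Re z>0\,,
\end{equation}
and $\mathsf f$ is even in $z$. Let $\mathsf k_{\al\be}$ be the functions \eqref{K} built from $\mathsf f$. Inspection of \eqref{K} shows that
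\[
K_{\al_i\al_j}(z_i-z_j)=\mathsf k_{\al_i\al_j}(z_i-z_j)\,\exp\Big\{q_i\cdot q_j\Big(\frac\om4(y_i-y_j)\,\mathrm{sgn}(x_i-x_j)+c_\infty\Big)\Big\}\,.
\]
For a neutral configuration, summation by parts gives
\begin{equation}\label{local}
\mathcal W=\prod_j\mathsf z_{\al_j}\prod_{i<j}\mathsf k_{\al_i\al_j}(z_i-z_j)\;\exp\Big\{-\int_\R\mathcal H(h(x))\,\dd x+\ii\sum_j\Im y_j\,\big[\mathcal H(h(x_j^+))-\mathcal H(h(x_j^-))\big]\Big\}\,,
\end{equation}
where the $\mathsf z_\al$ are constants and $\mathcal H(h)=\frac\om4h\cdot h+\frac12\wt\ga\cdot h$.

Formula \eqref{local} also defines a weight per period for an $L$-periodic configuration with an $L$-periodic height function. The interactions with all periodic images, including a particle's own, amount to replacing $\F$ in \eqref{W} by
\[
\F^\sharp(\theta)=\F(\theta)\prod_{l\ne0}\mathsf f(\theta+lL)\,.
\]
Summing over the height $h$ at the origin, we obtain the partition function on the circle:
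\begin{equation}\label{ZL}
Z_L=\sum_{m\ge0}\sum_{|d|\le m}\ \int_{0<x_j<L}\mathcal Dz\;W[\F^\sharp]\,\ex{\frac12\wt\ga\cdot Y+\ii\vartheta d}\sum_{h\in\mathbb L}\ex{-L\mathcal H(h)+\frac\om2h\cdot Y}\,.
\end{equation}

\begin{lemma}\label{far}
There are bounded sequences $\mathbf e_\al,\mathbf r_\al$ and a matrix $\mathsf h$ such that $\ln\mathsf k_{\al\be}(z)=\mathbf r_\al\cdot\ex{-z\mathsf h}\mathbf e_\be$ for $\Re z>0$. The matrix $\mathsf h$ is a direct sum of bidiagonal blocks of bounded size, with subdiagonal entries $1$. Its diagonal consists of six copies of $\N^*$ and three copies of $2\nu\N^*$.
\end{lemma}

\Proof Close the contour in \eqref{f} upwards. Counted with multiplicity, the poles $t=\ii\lambda$ are contained in the list made of two copies of $\N^*$ and one copy of $2\nu\N^*$. Split this list into groups of bounded size, enclosed by contours of bounded length which stay at a fixed distance from all poles. The function $\kappa(t)/(t\sinh\pi t)$ is bounded on these contours.

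In the integral around a group $\lambda_1,\dots,\lambda_p$, one may replace $\lambda\mapsto\ex{-\lambda z}$ by its Newton interpolation polynomial at these nodes. The integral is thus a combination, with bounded coefficients, of the divided differences of $\ex{-\lambda z}$. These form the first column of $\ex{-z\mathsf b}$, where $\mathsf b$ is bidiagonal with diagonal $\lambda_1,\dots,\lambda_p$. This represents $\ln\mathsf f$, and hence each $\ln\mathsf k_{\al\be}$, with one copy of the list. Take one copy for each $\be\in\{A,1,2\}$. Since $\sum_\be\ln\mathsf k_{\al\be}=0$, one can set $\mathbf e_B=-\mathbf e_A-\mathbf e_1-\mathbf e_2$. \qed

\subsection{Construction of the operator}

We use the notation $(y)_\infty=\prod_{n\ge1}(1-y^n)$.

\begin{prop}\label{transfer}
Let $\mathcal U$ be a relatively compact open subset of $\{|\Re\ga_1|,|\Re\ga_2|<1\}$. For every $r>0$, the series $\G=\sum_m\G^{(m)}$ converges absolutely and uniformly on $\mathcal U$. If $\eta$ is small and $D$ is large, there are a Hilbert--Schmidt operator $\T$, a vector $B_-$ and a covector $B_+$ such that, with $L=JD$,
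\begin{equation}\label{TT}
\G\big(2\varrho\,\ex{-L/2}\big)=B_+\T^{J-1}B_-\quad(J\ge1)\,,\qquad
\Tr\T^J=\frac{Z_L}{(1-\ex{-L})^2\,(\ex{-L})_\infty^6\,(\ex{-2\nu L})^3_\infty}\quad(J\ge2)\,.
\end{equation}
The operator $\T$ is holomorphic on $\mathcal U$. The vectors $B_\pm$ are holomorphic in $(\ga_1,\ga_2)\in\mathcal U$ and in $\varrho$ near $[1,\ex{D/2}]$.
\end{prop}

\Proof \emph{A global bound.} Translate all particles in \eqref{Gm} by $L/2$. The one-body factors of species $A$ and $B$ become $\exp\{\mp\ii\varrho(\ex{z-L}-\ex{-z})\}$. Their modulus is at most $1$. Outside $[0,L]$ it is at most $\exp(-c\,\ex{\delta_j})$, where $\delta_j=\mathrm{dist}(x_j,[0,L])$.

Choose $\eps$ such that $|\Re\wt\ga_\iota|\le(1-2\eps)\om$ on $\mathcal U$. Then $|\ex{\frac12\wt\ga\cdot Y+\ii\vartheta d}|\le\exp\{CN+(1-2\eps)\frac\om2\sum_\iota\int|h_\iota|\}$, and for integer $h_\iota$,
\[
(1-\eps)\tfrac\om4h_\iota^2-(1-2\eps)\tfrac\om2|h_\iota|\ \ge\ \tfrac{\eps\om}4h_\iota^2-\tfrac\om4\mathbf 1_{|h_\iota|=1}\,.
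\]
The set where $h_\iota$ is odd has measure at most $L+\sum_{\al_j=A,B}\delta_j$. Also $\int_{\R\setminus[0,L]}h_\iota^2\ge2\sum_{\al_j=\iota}\delta_j-\sum_{\al_j=A,B}\delta_j$. By Proposition \ref{stab}, the integrand of \eqref{Gm} is therefore bounded by
\begin{equation}\label{global}
\exp\Big\{C(L+N)-c|X|^2-c\int_0^L|h|^2-c\sum_j\delta_j\Big\}\,,
\end{equation}
with $c,C$ independent of $D$ and $J$. This is summable over all configurations. Convergence follows for $r\le2$, and then for all $r$ because the modulus of the integrand decreases with $r$.

\emph{Cells.} Cut $\R$ at $0,D,\dots,JD$. A configuration becomes a chain $X_0,X_1,\dots,X_{J+1}$. Here $X_0$ and $X_{J+1}$ are configurations on half-lines. The others belong to the space $\mathfrak C$ of configurations in $[0,D)$, each equipped with a value $h\in\mathbb L$ of the height at its left end. By \eqref{local} and Lemma \ref{far}, the integrand of \eqref{Gm} has the form
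\begin{equation}\label{chain}
\prod_{j=0}^Jk(X_j,X_{j+1})\ \exp\sum_{l\ge j+2}\mathbf r(X_l)\cdot\Lambda^{l-j-2}\,\mathbf e(X_j)\,,\qquad \Lambda=\ex{-D\mathsf h}\oplus\ex{-D}\mathbf 1_2\,.
\end{equation}
The factor $k(X_j,X_{j+1})$ contains the matching condition for the heights, the weight internal to $X_{j+1}$, and the interaction between the two cells. For $j=0$ it also contains the weight internal to $X_0$. For $1\le j<J$ it is a fixed kernel on $\mathfrak C^2$.

The vector $\mathbf e(X)$ is the sum over the particles of $X$ of $\ex{-(D/2+x_+-z_i)\mathsf h}\mathbf e_{\al_i}$, where $x_+$ is the right end of the cell. The vector $\mathbf r(X)$ is defined symmetrically, using the left end and the transpose of $\mathsf h$. The two extra components account for the one-body factors. The potential $\varrho\,\ex{-z}$ is emitted by $X_0$ only, and the potential $\varrho\,\ex{z-L}$ is received by $X_{J+1}$ only. For large $D$, the operator $\Lambda$ is trace class on $\ell^2$, and
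\begin{equation}\label{er}
\|\Lambda\|\le\tfrac18\,,\qquad \|\mathbf e(X)\|+\|\mathbf r(X)\|\le C\ex{-cD}|X|+C\,.
\end{equation}

Let $\bar k$ be the supremum of $|k|$ over the parameters $\ga_1,\ga_2,\varrho$. The proof of \eqref{global} is unchanged if these parameters vary from cell to cell. By \eqref{er}, the exponent in \eqref{chain} is at most $C\ex{-cD}\sum|X_j|^2+CJ$ in modulus. Hence, for large $D$ and all $J\geq1$,
\begin{equation}\label{prodk}
\prod_{j=0}^J\bar k(X_j,X_{j+1})\le\prod_{j=0}^{J+1}\mathfrak m(X_j)\,,
\end{equation}
where $\mathfrak m(X)=C_D\,\ex{-c(|X|^2+|h|^2)}$ on $\mathfrak C$, and $\mathfrak m(X)=C_D\,\ex{-c|X|^2}\prod_iC\ex{-c\delta_i}$ for the two outer cells. The constant $c$ does not depend on $D$.

\emph{From the global bound to a local one.} We use a device familiar from ergodic optimisation, known as Ma\~n\'e's lemma. For $X\in\mathfrak C$, define
\[
\Phi(X)=\sup\ \frac{\bar k(X_0,X_1)\cdots\bar k(X_{J-1},X_J)}{\mathfrak m(X_0)\cdots\mathfrak m(X_{J-1})\,\mathfrak m(X_J)^{1/2}}\,,
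\]
the supremum being over all $J\ge1$ and all chains with $X_J=X$. This function is lower semicontinuous off a null set. Set
\[
k'(X_0,X)=\frac{k(X_0,X)}{\Phi(X)}\,,\qquad k'(X,X')=\frac{\Phi(X)\,k(X,X')}{\Phi(X')}\,,\qquad k'(X,X_{J+1})=\Phi(X)\,k(X,X_{J+1})\,.
\]
Any height can be reached and cancelled within an outer cell, so $0<\Phi<\infty$ almost everywhere by \eqref{prodk}. The definition of $\Phi$ bounds the first two kernels by $\mathfrak m(X_0)\mathfrak m(X)^{1/2}$ and $\mathfrak m(X)^{1/2}\mathfrak m(X')^{1/2}$. Inequality \eqref{prodk} bounds the third by $\mathfrak m(X)^{1/2}\mathfrak m(X_{J+1})$. Replacing $k$ by $k'$ changes neither open nor periodic products.

\emph{The operator.} Let $\mathfrak F$ be the bosonic Fock space over $\ell^2$, with $[\mathsf a(\mathbf r),\mathsf a^\dagger(\mathbf e)]=\mathbf r\cdot\mathbf e$, and let $\mathrm{Sym}(\Lambda)$ be the second quantisation of $\Lambda$. Define $\T$ on $L^2(\mathfrak C;\mathfrak F)$ by the kernel
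\[
\T(X',X)=k'(X,X')\;\ex{\mathsf a^\dagger(\mathbf e(X))}\,\mathrm{Sym}(\Lambda)\,\ex{\mathsf a(\mathbf r(X'))}\,.
\]
With $\mathsf N$ the number operator, $\mathrm{Sym}(\Lambda)=2^{-\mathsf N}\,\mathrm{Sym}(4\Lambda)\,2^{-\mathsf N}$. The middle factor is trace class, and $\|\ex{\mathsf a^\dagger(\mathbf e)}2^{-\mathsf N}\|\le\ex{\|\mathbf e\|^2}$. So the trace norm of $\T(X',X)$ is at most
\[
C\,\mathfrak m(X)^{1/2}\mathfrak m(X')^{1/2}\,\ex{\|\mathbf e(X)\|^2+\|\mathbf r(X')\|^2}\,.
\]
By \eqref{er}, this is square integrable for large $D$. Thus $\T$ is Hilbert--Schmidt and holomorphic on $\mathcal U$. In the same way,
\[
B_-(X)=\int\dd X_0\,k'(X_0,X)\,\ex{\mathsf a^\dagger(\mathbf e(X_0))}|0\rangle\,,\qquad B_+(X)=\int\dd X_{J+1}\,k'(X,X_{J+1})\,\langle0|\ex{\mathsf a(\mathbf r(X_{J+1}))}
\]
are square integrable and holomorphic. Normal ordering $B_+\T^{J-1}B_-$ gives the integral of \eqref{chain}. Finally, the identity
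\[
\Tr\big[\ex{\mathsf a^\dagger(\mathbf e)}\mathrm{Sym}(\Lambda^J)\ex{\mathsf a(\mathbf r)}\big]=\frac{\exp\{\mathbf r\cdot(1-\Lambda^J)^{-1}\mathbf e\}}{\det(1-\Lambda^J)}
\]
produces the interactions with all periodic images. Hence $\Tr\T^J=Z_L/\det(1-\Lambda^J)$, and Lemma \ref{far} gives the determinant. \qed

\section{The gas on a circle}\label{S6}

\begin{theorem}\label{circle}
For $\eta$ small enough and every $L>0$,
\begin{equation}\label{ZLexact}
Z_L=\frac{(\ex{-L})^2_\infty\,(\ex{-2\nu L})^3_\infty}{(\ex{-2L})_\infty\,(\ex{-2(1-\Delta)L})^3_\infty}\ \sum_{n\in\Z}\ex{-L\left[\frac\Delta2\ga_1\ga_2+\Delta n(n+\Gamma)+(1-\Delta)sn\right]}\,.
\end{equation}
\end{theorem}

\subsection{Poisson summation and reduction to small $L$}

Let $t_n=2\pi n/L$, and for $0<\Im\theta<2\pi$ set
\[
\F_L(\theta)=\exp\Big\{-\sum_{n\ge1}\frac{\kappa(t_n)}n\,\frac{\cos t_n(\theta-\ii\pi)}{\sinh\pi t_n}\Big\}\,.
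\]
Poisson summation applied to $(\ln\F)''$ gives $(\ln\F^\sharp)''=\frac\om{2L}+(\ln\F_L)''$. Both functions are even in $\theta-\ii\pi$, so $\F^\sharp(\theta)=C_L\,\ex{\om(\theta-\ii\pi)^2/4L}\,\F_L(\theta)$.

We apply the remark following \eqref{W}. By neutrality, the constant $C_L$ drops out. For $\psi=(\theta-\ii\pi)^2$, one finds that $\ln K_{\al_i\al_j}$ equals $q_i\cdot q_j\,(y_i-y_j)^2$ plus a constant. That constant is $-2\pi^2$ for equal species, $2\pi^2$ for the pair $AB$, $\pi^2/2$ for the pairs $A\iota$ and $\iota B$, and $0$ for the pair $12$. Summing over $i,j$ gives
\[
W[\F^\sharp]=W[\F_L]\,\exp\Big\{-\frac\om{4L}\big(Y\cdot Y+4\pi^2d^2\big)\Big\}\,.
\]
This factor completes the square in the sum over $h$ in \eqref{ZL}. The lattice $\mathbb L$ has covolume $2$ and dual $\frac12\mathbb L$. With $\zeta_j=\ex{2\ii\pi z_j/L}$, Poisson summation over $h$ yields
\begin{equation}\label{poisson}
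Z_L=\frac{2\pi}{\om L}\,\ex{\frac{L}{4\om}\wt\ga\cdot\wt\ga}\sum_{m,d}\ex{\ii\vartheta d-\frac{\om\pi^2d^2}L}\sum_{\mathbf l\in\mathbb L}\ex{-\frac{\pi^2}L\left[\frac{\mathbf l\cdot\mathbf l}\om+d(l_1+l_2)\right]+\frac{\ii\pi}\om\mathbf l\cdot\wt\ga}\,I_{m,d,\mathbf l}\,,\quad
I_{m,d,\mathbf l}=\int\mathcal Dz\,W[\F_L]\prod_j\zeta_j^{-\mathbf l\cdot q_j/2}.
\end{equation}
The last integrand is $L$-periodic, so the contours are now closed.

\begin{lemma}\label{analytic}
The sum over $(m,d)$ in \eqref{poisson} converges absolutely, and $Z_L$ is real analytic in $L>0$.
\end{lemma}

\Proof Take a periodic configuration with a periodic height function. Repeat it $J$ times along the line, and add a fixed set of particles at each end so that the height starts and ends at $0$. Apply Proposition \ref{stab}, take the $J$-th root and let $J\to\infty$. The weight per period is then seen to be at most
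\[
\exp\Big\{C(L+N)-c\int_0^L|h|^2-cN^2/L\Big\}\,.
\]
So the terms of given $m$ contribute $\mathrm O(\ex{-cm^2})$, locally uniformly in $L>0$.

After rescaling $x_j$ by $L$ in \eqref{poisson}, these terms are holomorphic in $L$ in a fixed disc around any $L_1>0$. They are bounded there by $C\ex{Cm^2}$, because the pair functions are bounded on the contours. By the two-constants theorem, they are $\mathrm O(\ex{-cm^2/2})$ in a smaller disc. \qed

It is therefore enough to prove \eqref{ZLexact} for small $L$. We may then move the five lines $\Im z=j\eta$, $|j|\le2$, to the circles $|\zeta|=2^{-j}$ without crossing any singularity. Write $\mathsf a,\mathsf b,\mathsf v$ for the variables $\zeta$ of species $A$, of species $B$, and of species $1$ or $2$. Factor $1-\ex{2\ii\pi\theta/L}$ out of $\F_L(\theta)$ near $\Im\theta=0$, and expand the logarithms of all other factors in Fourier series. This gives
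\begin{gather}
W[\F_L]=L^{-N}\,W_0\,\exp\Big\{-\sum_{n\ge1}\frac1n\sum_{i,j}\M_{\al_i\al_j}(t_n)\,\zeta_i^n\zeta_j^{-n}\Big\}\,,\label{WFL}\\
W_0=\prod_{i\ne j,\ \al_i=\al_j}\Big(1-\frac{\zeta_i}{\zeta_j}\Big)\ \prod_{\mathsf a,\mathsf b}\Big(-\frac{\mathsf a}{\mathsf b}\Big)\ \prod_{\mathsf a,\mathsf v}\frac1{1-\mathsf a/\mathsf v}\ \prod_{\mathsf v,\mathsf b}\frac1{1-\mathsf v/\mathsf b}\,.\nonumber
\end{gather}

\subsection{A free fermion identity}

Let $\varepsilon_1,\dots,\varepsilon_4$ be the canonical basis of $\mathbb C^4$. Attach to the four species the roots
\[
\mathbf a_A=\varepsilon_1-\varepsilon_2\,,\qquad \mathbf a_1=\varepsilon_2-\varepsilon_3\,,\qquad \mathbf a_B=\varepsilon_3-\varepsilon_4\,,\qquad \mathbf a_2=\varepsilon_4-\varepsilon_1\,.
\]
Let $\mathsf w$ be the permutation matrix $\varepsilon_1\mapsto\varepsilon_3\mapsto\varepsilon_2\mapsto\varepsilon_4\mapsto\varepsilon_1$. Set $\mathbf p_n=\sum_j\mathbf a_{\al_j}\zeta_j^n$ and
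\[
\langle Q\rangle_{m,d,\mathbf l}=\frac1{N_A!N_B!\,m!^2}\oint\prod_j\frac{\dd\zeta_j}{2\ii\pi\zeta_j}\,\zeta_j^{-\mathbf l\cdot q_j/2}\;W_0\,Q\,.
\]

\begin{lemma}\label{free}
For all $d\in\Z$ and $\mathbf l\in\mathbb L$, as formal power series in $H_n\in\mathbb C^4$,
\begin{equation}\label{gauss}
\sum_{m\ge|d|}\Big\langle\exp\sum_{n\ne0}H_n\cdot\mathbf p_n\Big\rangle_{m,d,\mathbf l}=\delta_{\mathbf l,0}\ \exp\sum_{n\ge1}n\,H_n\cdot(1-\mathsf w)H_{-n}\,.
\end{equation}
For $n\geq1$, give $\mathbf p_{-n}$ degree $n$ and $\mathbf p_n$ degree $0$. Then $\langle Q\rangle_{m,d,\mathbf l}=0$ for every polynomial $Q$ of degree less than $\frac14N_B^2-C(d^2+|\mathbf l|^2)$.
\end{lemma}

\Proof We use the boson--fermion correspondence \cite[Chapter 5]{Kac}. Let $\psi_i,\psi_i^*$, $1\le i\le4$, be free fermions with $\psi_i(\zeta)\psi_j^*(\zeta')\sim\psi^*_i(\zeta)\psi_j(\zeta')\sim\delta_{ij}/(\zeta-\zeta')$. Let $J_n$ be the vector of the four current modes. For $\mu\in\Z^4$, let $|\mu\rangle$ be the lowest state of charge $\mu$; its energy is $\mu\cdot\mu/2$. If $\mathbf a_\al=\varepsilon_i-\varepsilon_j$, put $V_\al=\psi_i\psi_j^*$. We need three standard facts.
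\begin{itemize}
\item The radially ordered correlator is
\[
\langle\lambda|\prod_j V_{\al_j}(\zeta_j)|\mu\rangle=\pm\prod_j\zeta_j^{\mathbf a_{\al_j}\cdot\mu}\prod_{i<j}(\zeta_i-\zeta_j)^{\mathbf a_{\al_i}\cdot\mathbf a_{\al_j}}
\]
if $\lambda=\mu+\sum\mathbf a_{\al_j}$, and vanishes otherwise.
\item One has $[H\cdot J_n,V_\al(\zeta)]=\zeta^n(H\cdot\mathbf a_\al)V_\al(\zeta)$ and $[H\cdot J_n,H'\cdot J_{n'}]=n\,\delta_{n+n',0}\,H\cdot H'$.
\item The modes $\oint\psi_i\psi_j^*\,\frac{\dd\zeta}{2\ii\pi}$ represent the matrix units $e_{ij}$. They generate an action of $SL_4$ on each of the finite dimensional energy eigenspaces.
\end{itemize}

Let $\bar l=(l_1+l_2)/2$, and choose
\[
\mu=(-d-l_2,\ d+l_1-\bar l,\ -\bar l,\ 0)\,,\qquad \lambda=\mu+d\,(\mathbf a_A-\mathbf a_B)\,.
\]
Then $\mathbf a_A\cdot\mu=-2d-\bar l$, $\mathbf a_B\cdot\mu=-\bar l$ and $\mathbf a_\iota\cdot\mu=d+l_\iota$. Comparing powers of each variable, we see that $W_0\prod\zeta_j^{-1-\mathbf l\cdot q_j/2}$ equals the above correlator up to a sign. This sign does not depend on $m$. Indeed, let one variable of each species tend to a common point. Both functions then behave as
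\[
\frac1{(\mathsf a-\mathsf v_1)(\mathsf v_1-\mathsf b)(\mathsf b-\mathsf v_2)(\mathsf a-\mathsf v_2)}
\]
times the same function for $m-1$.

From the outside in, the five circles carry $\mathsf v,\mathsf a,\mathsf v,\mathsf b,\mathsf v$, the middle one with a minus sign. Put $\mathcal J_\pm=\sum_{n\ge1}H_{\pm n}\cdot J_{\pm n}$ and $U=e_{23}+e_{41}$. The left-hand side of \eqref{gauss} is then
\begin{equation}\label{matel}
\pm\langle\lambda|\,\ex{\mathcal J_+}\ex{\mathcal J_-}\,\mathsf g\,\ex{-\mathcal J_-}\ex{-\mathcal J_+}|\mu\rangle=\pm\,\ex{\sum_{n\geq1} nH_n\cdot H_{-n}}\langle\lambda|\,\ex{\mathcal J_+}\mathsf g\,\ex{-\mathcal J_-}|\mu\rangle\,,\qquad \mathsf g=\ex{U}\ex{e_{12}}\ex{-U}\ex{e_{34}}\ex{U}\,.
\end{equation}
Multiplying out the $4\times4$ matrices gives
\[
\mathsf g=\begin{pmatrix}0&1&0&-1\\0&1&1&0\\1&0&1&1\\0&1&0&0\end{pmatrix}=\hat{\mathsf w}\,\mathsf u\,,\qquad
\hat{\mathsf w}=e_{31}+e_{23}+e_{42}-e_{14}\,,\qquad \mathsf u=1+e_{13}+e_{14}+e_{32}-e_{42}\,.
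\]
Grade the fermionic Fock space by the difference of the first two charges. The operator $\mathsf u-1$ strictly raises this grading, $\mathcal J_\pm$ preserve the charges, and $\hat{\mathsf w}$ acts on charges and currents as $\mathsf w$. Since
\[
(\mathsf w^{-1}\lambda)_1-(\mathsf w^{-1}\lambda)_2=\lambda_3-\lambda_4=-2d-\bar l=\mu_1-\mu_2\,,
\]
we may replace $\mathsf u$ by $1$ in \eqref{matel}. The matrix element then vanishes unless $\lambda=\mathsf w\mu$, which is equivalent to $\mathbf l=0$. In that case it equals $\pm\exp\{-\sum nH_n\cdot\mathsf wH_{-n}\}$. This proves \eqref{gauss} up to a sign.

To find the sign, take $H=0$ and $\mathbf l=0$. The $\mathsf v$-integrals are analytic continuations from the region $|\mathsf a|<|\mathsf v|<|\mathsf b|$. Since $\min(N_A,N_B)\le m$, the Cauchy identity and the orthogonality of Schur functions show that each species contributes $\prod(1-\mathsf a/\mathsf b)^{-1}$. Sending the radius of the $\mathsf a$-circle to infinity gives $0$ unless $N_AN_B=0$, and in that case the integral is $1$. So the sign is $+$.

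Finally, the moment of a polynomial of degree $R$ only involves vectors of energy at most $R+\mu\cdot\mu/2$. The operator $e_{34}^{N_B}$ shifts the charge by a vector of length $\sqrt2N_B$. It therefore annihilates all vectors of energy less than $N_B^2/4$. \qed

\subsection{Proof of Theorem \ref{circle}}

The rows and columns of $\E$, $\E_0$ and $\M$ sum to zero, so these matrices define bilinear forms on the three dimensional span of the roots. By \eqref{WFL}, $I_{m,d,\mathbf l}$ is the value at $\sigma=1$ of
\[
I_{m,d,\mathbf l}(\sigma)=\Big\langle\exp\Big\{-\sum_{n\ge1}\frac{\sigma^n}n\,\M(t_n)(\mathbf p_n,\mathbf p_{-n})\Big\}\Big\rangle_{m,d,\mathbf l}\,.
\]
The matrix $\M(t)$ decays exponentially. Hence, for small $L$, this function is holomorphic on $|\sigma|\le\ex{c/L}$ and bounded there by $\ex{C(m^2+|\mathbf l|^2)}$, with $c,C$ independent of $L$. By Lemma \ref{free}, it vanishes at $\sigma=0$ to order at least $\eps\big[\frac14N_B^2-C(d^2+|\mathbf l|^2)\big]$, for any $\eps\in(0,1)$.

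Apply the Schwarz lemma, with $\eps$ so small that the Gaussian factor in \eqref{poisson} dominates the loss in $\mathbf l$. We get $L_0>0$, independent of $d$, such that for $L<L_0$ and fixed $d$ the summand of \eqref{poisson} is $\mathrm O(\ex{-m^2-|\mathbf l|^2})$, uniformly in $|\sigma|\le1$. We may thus sum over $m$ first, and compute this sum from its Taylor series in $\sigma$.

One checks on the basis vectors that $\E_0\big((1-\mathsf w)H,\mathbf a_\al\big)=H\cdot\mathbf a_\al$. So \eqref{gauss} states that, for $\mathbf l=0$, the $\mathbf p_{\pm n}$ have the moments of the formal Gaussian weight $\exp\{-\sum\frac1n\E_0(\mathbf p_n,\mathbf p_{-n})\}$. Let $\det'$ be the minor obtained by deleting row and column $B$. Since $\det'\E_0=1$, Wick's theorem gives
\[
\sum_mI_{m,d,\mathbf l}(\sigma)=\delta_{\mathbf l,0}\prod_{n\ge1}\frac1{\det'\big(\E_0+\sigma^n\M(t_n)\big)}\,.
\]
From \eqref{E}, $\det'\E=\kappa^3(1+\x)/(1-\x)$. Hence, with $\x=\ex{-2\pi^2/L}$ from now on,
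\[
\sum_mI_{m,d,\mathbf l}=\delta_{\mathbf l,0}\ \frac{(\x^2)_\infty^2\,(\x^{1/\nu})^3_\infty}{(\x)_\infty\,(\x^{\om/\nu})^3_\infty}\,.
\]
The modular identity $(\x^k)_\infty=\sqrt{L/\pi k}\ \ex{\pi^2k/12L-L/12k}\,(\ex{-2L/k})_\infty$ turns this ratio into the prefactor of \eqref{ZLexact}, multiplied by $\frac12\om^{3/2}\sqrt{L/\pi}\;\ex{-L\nu^2/4\om}$. The remaining sum in \eqref{poisson} is
\[
\sum_{d\in\Z}\ex{\ii\vartheta d-\om\pi^2d^2/L}=\sqrt{\frac L{\pi\om}}\ \sum_{n\in\Z}\ex{-\frac L{4\om}(\Gamma+s\nu+2n)^2}\,.
\]
The powers of $L$, $\pi$ and $\om$ cancel against $2\pi/\om L$. Since
\[
\wt\ga\cdot\wt\ga-\nu^2-(\Gamma+s\nu+2n)^2=-2\ga_1\ga_2-4n(n+\Gamma)-4s\nu n\,,
\]
we obtain \eqref{ZLexact} for $L<L_0$. Lemma \ref{analytic} extends it to all $L>0$. \qed

\section{Proof of the main results}\label{S7}

\subsection{Proof of Theorem \ref{main}}

\emph{Convergence.} If $\ga_2=-\bar\ga_1$, all terms of \eqref{series} are non-negative by Lemma \ref{herm}, so the series converges by Proposition \ref{transfer}. Absolute convergence in general follows from the Cauchy--Schwarz inequality.

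\emph{The spectrum.} By \eqref{TT} and \eqref{ZLexact}, with $L=JD$ and $J\ge2$,
\[
\Tr\T^J=\frac{\sum_{n}\ex{-L\left[\frac\Delta2\ga_1\ga_2+\Delta n(n+\Gamma)+(1-\Delta)sn\right]}}{(1-\ex{-L})^2\,(\ex{-L})^4_\infty\,(\ex{-2L})_\infty\,(\ex{-2(1-\Delta)L})_\infty^3}=\sum_{E\in\mathcal E_s}N_E\,\ex{-LE}\,.
\]
Here $N_E\in\N$, and $\mathcal E_s$ is the set of the following functions of $(\ga_1,\ga_2)$:
\begin{equation}\label{Es}
E=\tfrac\Delta2\ga_1\ga_2+\Delta n(n+\Gamma)+(1-\Delta)(sn+2j)+k\,,\qquad n\in\Z\,,\quad j,k\in\N\,.
\end{equation}
The function $E_0=\frac\Delta2\ga_1\ga_2$ has $N_{E_0}=1$. The traces determine the regularised determinant:
\[
{\det}_2(1-w\T)=\prod_{E\in\mathcal E_s}\Big[\big(1-w\,\ex{-DE}\big)\exp\big(w\,\ex{-DE}\big)\Big]^{N_E}\,.
\]
Consider the generating function
\[
\Xi(w)=\sum_{J\ge1}w^{J-1}\,\G\big(2\varrho\,\ex{-JD/2}\big)=B_+(1-w\T)^{-1}B_-\,.
\]
By \cite[Chapter 9]{Si}, the product ${\det}_2(1-w\T)\,\Xi(w)$ is holomorphic in $w\in\mathbb C$, jointly with $\ga_1,\ga_2,\varrho$. So the polar set of $\Xi$ is a union of hypersurfaces $w=\ex{DE}$ with $E\in\mathcal E_s$, and the pole attached to $E_0$ is at most simple.

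Now $\Xi$ does not depend on the sign $s$. Hence only functions $E\in\mathcal E_+\cap\mathcal E_-$ occur. Such a function determines $n$ through its dependence on $\Gamma$. It is therefore of the form \eqref{Es} with $sn$ replaced by $|n|$, so that $2E$ is one of the exponents in \eqref{full}.

\emph{The expansion.} Every $r\le2$ can be written as $2\varrho\,\ex{-JD/2}$ with $\varrho\in[1,\ex{D/2}]$. Let $\ga_1,\ga_2$ be real. Cauchy's formula for the Taylor coefficients of $\Xi$ gives an asymptotic expansion
\[
\G(r)\simeq\sum_{E,p}c_{E,p}(\ln r)\,(\ln r)^p\,r^{2E}\,,
\]
with finitely many $p$ for each $E$, and bounded coefficients $c_{E,p}$ of period $D/2$. The leading coefficient is a uniform limit of translates of a continuous function, so it is continuous. Repeat the construction with a cell length $D'$ such that $D'/D\notin\mathbb Q$. The difference of the two leading coefficients is almost periodic and tends to zero, hence vanishes. A continuous function with two incommensurate periods is constant. Subtracting the leading term and iterating proves ii).

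Now let $\ga_1,\ga_2$ be complex with $|\Re\Gamma|<1/\Delta$. Every pole other than $E_0$ satisfies
\[
2\Re(E-E_0)\ge\min\big(4-4\Delta,\ 2-2\Delta|\Re\Gamma|\big)\,.
\]
The same argument gives \eqref{lead} locally uniformly, and $C$ is holomorphic. Since $\G_{\ga,0}=1$, we have $C(\ga,0)=1$.

\emph{Positivity.} Let $\ga\in(-1,1)$. Lemma \ref{herm} gives $C(\ga,-\ga)\ge0$. Suppose that $C(\ga,-\ga)=0$. For real $\ga'$, the Cauchy--Schwarz inequality and \eqref{lead} give, for some fixed $\delta>0$,
\[
\big|r^{-\Delta\ga\ga'}\G_{\ga,\ga'}(r)\big|^2\le r^{-2\Delta\ga\ga'}\,\G_{\ga,-\ga}(r)\,\G_{-\ga',\ga'}(r)=\mathrm O\big(r^{\delta-\Delta(\ga+\ga')^2}\big)\,.
\]
So $C(\ga,\ga')=0$ for $\ga'$ close to $-\ga$. By analytic continuation along the segment from $-\ga$ to $0$, we get $C(\ga,0)=0$, a contradiction. \qed

\subsection{Proof of Theorem \ref{sumrule}}

The series $\sum\G^{(m)}$ and the estimate \eqref{lead} are uniform in a complex neighbourhood of $(0,0)$, so both may be differentiated. This gives
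\[
\G_\varphi(r)=-\frac4{g^2}\,\partial_{\ga_1}\partial_{\ga_2}\G_{\ga_1,\ga_2}(r)\Big|_{(0,0)}=-\frac{4\Delta}{g^2}\ln r+\mathrm{const}+\mathrm O(r^\delta)\,,\qquad \frac{4\Delta}{g^2}=\frac1{2\pi}\,.
\]
By Lemma \ref{herm}, the integrand of $\G_\varphi$ contains $|\mathscr F^\varphi_{\bs\tau}|^2$. Integrating over the common translation of the rapidities gives $\G_\varphi(r)=\frac1{2\pi}\int K_0(\mu r)\,\dd\rho(\mu)$. Here $\rho$ is a positive measure, supported above the lowest mass, whose total mass is twice the left-hand side of \eqref{SR}. As $r\to0$, the ratio $K_0(\mu r)/\ln(1/r)$ tends to $1$ and is uniformly bounded on the support of $\rho$. Fatou's lemma shows that $\rho$ is finite, and dominated convergence gives $\int\dd\rho=1$. \qed

\section{Conclusion}

We have shown that the two-point functions built from the Sine-Gordon form factors have the free boson as their ultraviolet limit, with the exact scaling dimensions, the expected correction exponents and the canonical normalisation of the field. This establishes the short-distance property required by the identification conjectured in \cite{KS,Lu}.

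Several questions are not settled here. We do not compute the constant $C(\ga_1,\ga_2)$, which should be a ratio of the vacuum expectation values of \cite{LZ}. We treat neither $|\Re\ga|\ge1$ nor the soliton creating operators. Nor do we treat multi-point functions, which a full identification with the functional integral would require.

\appendix

\section{Proof of the stability estimate}\label{AppA}

Call \emph{type} a species together with one of its lines in \eqref{cycles}; there are eight types. Let $\mathsf C=\E_0+\E_0^{\mathtt t}$. For $|y|\le4\eta$, it follows from \eqref{defF} and \eqref{K} that
\begin{equation}\label{fourier}
-\ln|K_{\al\be}(x+\ii y)|=\int_0^\infty\frac{\dd t}t\Big\{\big(\mathsf C_{\al\be}\ex{-t|y|}+\M_{\al\be}\ex{-ty}+\M_{\be\al}\ex{ty}\big)\cos tx-q_\al\cdot q_\be\,\frac{\kappa(t)}{\sinh\pi t}\Big\}\,.
\end{equation}
To continue \eqref{defF} below the real axis, one factors out $-\ii\sinh(\theta/2)$, which corresponds to $\kappa=1$. The coefficient of $\cos tx$ in \eqref{fourier} defines a real symmetric $8\times8$ matrix $\mathbb K(t)$.

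For $\rho\in\R^8$, let $\rho_j\in\R^4$ be its part on the line $\Im z=j\eta$. Put $\bar\rho=\sum_j\rho_j$ and $q(\rho)=\sum_\al q_\al\bar\rho_\al$. Square brackets denote quadratic forms. We first show that, for small $\eta$,
\begin{equation}\label{Kpos}
\mathbb K(t)[\rho]\ge(1-\eps)\frac\om{2\pi t}|q(\rho)|^2+c\min(t,1)|\rho|^2\,.
\end{equation}
A direct computation from \eqref{E} gives
\[
\mathsf C[\bar\rho]=(\bar\rho_A-\bar\rho_B)^2+\tfrac12|q(\rho)|^2\,,\qquad
\Sigma:=(\E+\E^{\mathtt t})[\bar\rho]=\kappa\tanh\tfrac{\pi t}2\,(\bar\rho_A-\bar\rho_B)^2+\tfrac14\big(\coth\tfrac{\pi t}2+\coth\tfrac{\xi t}2\big)|q(\rho)|^2\,.
\]
Hence $\Sigma\ge\frac\om{2\pi t}|q(\rho)|^2$ and $\Sigma\ge c\min(t,1)\,\mathsf C[\bar\rho]$.

Let $\lambda=\ex{-t\eta}$. The $5\times5$ matrix $(\lambda^{|j-k|})$ is bounded below by $\frac{1-\lambda}{1+\lambda}$. Thus $\big(\frac{\lambda^{|j-k|}-1}{1-\lambda}\big)$ is bounded, and is at least $\frac12$ on vectors of zero sum. It is consequently at least $\frac14-C\,\mathbf 1\mathbf 1^{\mathtt t}$. Since $\mathsf C\ge0$ and $\sum_j\mathsf C[\rho_j]=2|\rho|^2$, the $\mathsf C$-term of $\mathbb K[\rho]$ is at least
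\[
\big(1-C(1-\lambda)\big)\,\mathsf C[\bar\rho]+\tfrac12(1-\lambda)|\rho|^2\,.
\]
Next expand $\ex{\pm ty}$ in the $\M$-terms. One has $\M+\M^{\mathtt t}=\mathrm O(\ex{-ct}/t)$ and $\M-\M^{\mathtt t}=\mathrm O(\ex{-ct})$, and both matrices vanish on the kernel $\R(1,1,1,1)$ of $\mathsf C$. So the $\M$-terms equal
\[
(\M+\M^{\mathtt t})[\bar\rho]+\mathrm O\Big(\eta\min(t,1)\big(|\rho|\,\mathsf C[\bar\rho]^{1/2}+\eta|\rho|^2\big)\Big)\,.
\]
For small $\eta$, and with constants independent of $\eta$, we obtain
\[
\mathbb K(t)[\rho]\ge\Sigma-C\min(t\eta,1)\,\mathsf C[\bar\rho]+c\min(t\eta,1)|\rho|^2\,.
\]
There is $\delta=\delta(\eps)>0$ such that the negative term is at most $\eps\Sigma$ when $\eta\le\delta$ and $t\eta\le\delta$. When $t\eta\ge\delta$, the $\mathsf C$-term is at least $2\tanh(\delta/2)|\rho|^2$, while the $\M$-terms and $|q(\rho)|^2/t$ are $\mathrm o(1)|\rho|^2$ as $\eta\to0$. This proves \eqref{Kpos}. We now fix $\eta$.

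To remove the infinite self-energies, subtract from the potential between two particles of the same type the positive function
\[
\int_0^\infty\frac{2\cos tx}{t+R}\,\dd t=\int_0^\infty\frac{2u\,\ex{-u|x|}}{u^2+R^2}\,\dd u\,.
\]
This lowers the energy, and replaces $\mathbb K$ by $\wt{\mathbb K}=\mathbb K-\frac{2t}{t+R}$. At large $t$ one has $\mathbb K=2+\mathrm O(\ex{-ct})$, and $2-\frac{2t}{t+R}\ge\frac{t_*}t$ whenever $t,R\ge t_*$. Choose $t_*$ large, and then $R$ so large that $\frac{2t}R\le\frac c2\min(t,1)$ for $t\le t_*$. For all $t>0$, this gives
\[
\wt{\mathbb K}(t)[\rho]\ge(1-\eps)\frac\om{2\pi t}|q(\rho)|^2+c\,t\,\mathbf 1_{t\le1}|\rho|^2\,.
\]
The modified potentials are finite at $x=0$, so including the terms $i=j$ costs at most $CN$. Let $\hat\rho(t)\in\mathbb C^8$ have the components $\sum\ex{\ii tx_j}$, summed over the particles of each type. By neutrality the last term of \eqref{fourier} drops out, and
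\[
-\ln|W[\F]|\ge\frac12\int_0^\infty\frac{\dd t}t\,\wt{\mathbb K}(t)[\hat\rho(t)]-CN\,,
\]
where the form is extended as a Hermitian one. Plancherel's theorem gives $\int_0^\infty|q(\hat\rho)|^2t^{-2}\dd t=\pi\int|h|^2$. Positivity of the Fej\'er kernel gives $\int_0^1(1-t)|\hat\rho|^2\dd t\ge c|X|^2$. This proves Proposition \ref{stab}. \qed

\section{Hermiticity of the form factors}\label{AppB}

Set $\wt\Psi^{(\ga)}_{\bs\tau}(\bs\be)=\overline{\Psi^{(-\bar\ga)}_{\bs\tau^*}(\bar{\bs\be}^*)}$. By unitarity and crossing symmetry of $S$, these functions also satisfy \eqref{ax1}--\eqref{ax3}. We show that $\wt\Psi=\Psi$ by induction on $n$, the case $n=0$ being trivial. By Lemma \ref{poles}, it is enough to do so for small real $\ga$ and small $\eps=\xi-\pi>0$.

Fix distinct real $\be_2,\dots,\be_n$, and let $f(\theta)=(\Psi-\wt\Psi)(\theta,\be_2,\dots,\be_n)$. By Lemma \ref{poles}, the only possible poles of $f$ in $0\le\Im\theta\le2\pi$ are at $\be_j+\ii\pi$. Their residues vanish by \eqref{ax1}, \eqref{ax3} and the induction hypothesis. Since $S(0)=-P$, equation \eqref{ax1} also gives $f(\be_j)=0$.

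The function $f$ decays exponentially in this strip. Indeed, the Bethe covector is bounded on $\mathscr C$. By \eqref{f}, the rest of the integrand of \eqref{FF} is at most $C\exp\{-\int(\frac\om4h^2-\frac{|\ga|}2|h|)\}$, where $h$ jumps by $1$ at each $\Re\be_j$ and by $-2$ at each $\Re u_k$. Between $\Re\theta$ and the other rapidities, $h$ is odd and so does not vanish.

By \eqref{ax2}, $f(\theta+2\ii\pi)=f(\theta)T(\theta)$, where $T=S_{21}(\be_2-\theta)\cdots S_{n1}(\be_n-\theta)\ex{\ii\pi\ga\sigma_1^z}$ is unitary on $\R$. The $L^2$ norm of $f$ on any horizontal line of the strip is thus at most its norm $\|f\|_2$ on $\R$. In $-1\le\Im\theta\le0$, the matrix $T^{-1}$ has only simple poles, at $\be_j-\ii\eps$. On $\Im\theta=-1$ it is bounded uniformly in $\eps$. Hence
\[
f(\theta)\prod_{j\ge2}\frac{\theta-\be_j+\ii\eps}{\theta-\be_j}
\]
is holomorphic in $|\Im\theta|\le1$, with $L^2$ norms at most $C\|f\|_2$ on the two boundary lines. It follows that $\sup_\R|f|\le C\|f\|_2$, uniformly in $\eps$.

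Since $n-1$ is odd, the explicit form of $S$ gives on $\R$, as $\eps\to0$,
\[
\|1+T(\theta)\|\le\mathrm o(1)+\pi|\ga|+C\sum_j\frac\eps{|\theta-\be_j+\ii\eps|}\,.
\]
The last sum tends to zero in $L^2(\R)$. Therefore $\|f+f(\cdot+2\ii\pi)\|_2\le\frac12\|f\|_2$ for small $\eps$ and $\ga$. On the other hand, the Fourier transform of $f+f(\cdot+2\ii\pi)$ is $(1+\ex{-2\pi t})\hat f(t)$, whose norm is at least that of $\hat f$. So $f=0$, which proves Lemma \ref{herm} in the soliton sector.

For a breather, note that $\be_{12}=\ii\mathfrak u_k+z$ corresponds to $\bar\be_2-\bar\be_1=\ii\mathfrak u_k-\bar z$. Complex conjugation therefore changes the sign of each residue. It also changes the sign of $r_k$, so the identity extends to all sectors. \qed

\end{document}
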